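\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\re}{\mathbb{R}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tH}{\widetilde H}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{On asymptotic completeness of $N$-particle discrete Schr\"odinger operators near the continuum limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove asymptotic completeness for any number of particles on the lattice $h\ze^d$, $d\ge3$, below any given energy, once the mesh size $h$ is small. This holds for an open dense set of rapidly decreasing many-body interactions, which may be strong and may form bound clusters. The wave and scattering operators converge to those of the continuum system. We also obtain completeness of the repulsive Hubbard model at low energy, for every particle number and every coupling.
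\end{abstract}

\section{Introduction}

We study $N\ge2$ particles in dimension $d\ge3$. A \emph{cluster} is a nonempty set $C\subset\{1,\dots,N\}$. Its center of mass is $\bar x_C$, and its internal coordinate $x^C=(x_i-\bar x_C)_{i\in C}$ ranges over a space $X^C$. An \emph{interaction} is a family $V=(V_C)_{|C|\ge2}$ of real functions $V_C\in\mathcal S(X^C)$. The interactions form a Fr\'echet space $\mathcal V$. The continuum Hamiltonian is
\[
H=H_0+\sum_C V_C(x^C),\qquad H_0=-\triangle\quad\text{on }L^2(\re^{dN}).
\]
Its discretization is $H_h=H_{0,h}+\sum_CV_C(x^C)$ on $\ell^2(h\ze^{dN})$, where each site has mass $h^{dN}$ and
\[
H_{0,h}v(x)=h^{-2}\sum_{|y-x|=h}\bigl(v(x)-v(y)\bigr).
\]

Let $H_C$ and $H_{C,h}$ be the corresponding operators for the particles of $C$ alone. The operator $H_{C,h}$ is a direct integral over the total quasi-momentum. We let $\Pi_{C,h}$ be the direct integral of the projections onto the pure point subspaces of the fibers, so that $\Pi_{C,h}=1$ if $|C|=1$. For a partition $a$ of $\{1,\dots,N\}$ put $H_{a,h}=\sum_{C\in a}H_{C,h}$ and $\Pi_{a,h}=\bigotimes_{C\in a}\Pi_{C,h}$. We call $H_h$ \emph{asymptotically complete below $E$} if the wave operators
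\[
\Omega^\pm_{a,h}=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_h}e^{-itH_{a,h}}\,\Pi_{a,h}1_{<E}(H_{a,h})
\]
exist and
\[
\bigoplus_a\Ran\Omega^\pm_{a,h}=\Ran 1_{<E}(H_h).
\]
The partition with one block is included, and accounts for the bound states. The continuum wave operators $\Omega_a^\pm$ are defined in the same way.

To compare the two systems we use the embedding of Nakamura and Tadano \cite{NT}. Fix $\varphi\in\mathcal S(\re^d)$ with orthonormal integer translates, such that $\int e^{-ix\cdot p}\varphi(x)dx$ has compact support in $(-2\pi,2\pi)^d$. Then $P_h^*v=\sum_zv(z)\varphi((\cdot-z)/h)$ is an isometry from $\ell^2(h\ze^d)$ into $L^2(\re^d)$. Its tensor powers are also written $P_h^*$.

\begin{thm}\label{main}
There is an open dense set $\mathcal R\subset\mathcal V$ such that the following holds for all $V\in\mathcal R$ and $E\in\re$.
\begin{enumerate}
\item[\rm(i)] There is $h_0>0$ such that $H_h$ is asymptotically complete below $E$ for every $0<h<h_0$.
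\item[\rm(ii)] As $h\to0$, $P_h^*\Omega^\pm_{a,h}P_h\to\Omega_a^\pm$ strongly, and the adjoints also converge strongly.
\end{enumerate}
The set $\mathcal R$ contains every $V$ with $H\ge cH_0$ for some $c>0$, in particular all nonnegative pair interactions.
\end{thm}

\begin{cor}
For $V\in\mathcal R$, all the scattering operators $P_h^*(\Omega^+_{a,h})^*\Omega^-_{a',h}P_h$, including those for rearrangement and break-up, converge strongly to $(\Omega_a^+)^*\Omega_{a'}^-$.
\end{cor}

The set $\mathcal R$ is defined in Section~\ref{sec-reg} by conditions on the continuum system only: no subsystem has a degenerate eigenvalue, an embedded eigenvalue or a threshold resonance. The proof of density perturbs all the $V_C$, and we do not claim density among pure pair interactions.

On a fixed lattice, the continuum limit describes low energies. This gives a result without any genericity condition.

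\begin{thm}\label{hubbard}
For each $r_0\ge1$ there is $E_0=E_0(d,N,r_0)>0$ with the following property. If the functions $v_{ij}\ge0$ vanish for $|x|>r_0$, then $H_{0,1}+\sum_{i<j}v_{ij}(x_i-x_j)$ on $\ell^2(\ze^{dN})$ is asymptotically complete below $E_0$, and only the channel of $N$ free particles occurs.
\end{thm}

Taking $v_{ij}=U\delta_0$ with $U\ge0$ and restricting to symmetry types gives the Bose and Fermi Hubbard models.

Nakamura and Tadano \cite[Theorem 1.1]{NT} proved that
\begin{equation}\label{NT}
\|P_h^*(H_h-i)^{-1}P_h-(H-i)^{-1}\|\to0\qquad(h\to0)
\end{equation}
for a class of potentials that includes the bounded uniformly continuous ones. See \cite{MNT} for other lattices, and Isozaki and Jensen \cite{IJ} for the continuum limit of one-particle scattering solutions. In the continuum, $N$-body completeness is due to Sigal and Soffer \cite{SS}, with another proof by Graf \cite{Gr}. It was obtained earlier under genericity conditions of the above kind by Faddeev for $N=3$, by Hagedorn \cite{Ha} for $N\le4$, and by Sigal \cite{Si}. The proofs in \cite{SS,Gr} use conservation of the center of mass velocity of a cluster, which fails for every $h>0$. For non-quadratic kinetic energies there are Mourre estimates \cite{De,Ge}, completeness for two magnons \cite{GS}, and completeness for a three-body model at negative energies \cite{BS}; see also \cite[Section 7.2]{BDN}. We know of no earlier completeness theorem for general $N$ on the lattice that allows strong interactions and bound clusters, outside exactly solvable models.

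Our proof borrows three ideas. Bound clusters are turned into elementary particles by a version of the transformation of Tani \cite{Ta} and Girardeau \cite{Gi}, built cluster by cluster as in \cite{CP}. The free estimates are those of Iorio and O'Carroll \cite{IO}. Embedded eigenvalues are removed as in Agmon, Herbst and Skibsted \cite{AHS}. The main new step is Proposition~\ref{stab}, a concentration-compactness argument showing that an $N$-body resolvent estimate survives small changes of the dispersion relations.

Section 2 contains the proofs of the theorems. Three auxiliary arguments are postponed to the Appendix.

\section{Proof}

We add a constant $c_0>1+\sum\|V_C\|_\infty$ to the energy of each particle, so that $H_C\ge1$ and $H_{C,h}\ge1$. With $K$ the total momentum, $H_C=K^2/|C|+H^C$, where $H^C$ acts in $L^2(X^C)$. Inner products are antilinear in the first entry.

\subsection{Composite particles}\label{sec-comp}

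We fix a finite set of \emph{species} $s$, each with a cluster $C_s$ and an energy $e_s$. Every particle $i$ is an \emph{elementary} species, with $C_i=\{i\}$ and $e_i=c_0$. A \emph{composite} species is a cluster $C_s$ with $|C_s|\ge2$, together with an isolated simple eigenvalue $e_s$ of $H^{C_s}$. Its normalized eigenfunction $\phi_s$ decays exponentially.

A \emph{channel} of $C$ is a set $\alpha$ of species whose clusters partition $C$. Put
\[
\cF_C=\bigoplus_\alpha L^2(\re^{d|\alpha|}),\qquad M_C=\bigoplus_\alpha\sum_{s\in\alpha}\frac{p_s^2}{|C_s|},\qquad T_C=\bigoplus_\alpha\sum_{s\in\alpha}\omega_s(p_s),
\]
where $x_s,p_s$ are the position and momentum of $s$, and $\omega_s(p)=p^2/|C_s|+e_s$. The channel of elementary species is the physical space $\cH_C$. The sum of the channels with $|\alpha|\ge2$ is denoted by $\cF'_C$.

We set $x_i=x_s$ for $i\in C_s$, so that functions of $x=(x_i)_{i\in C}$ act on $\cF_C$. One example is $\rho_D=\jap{\max_{i,j\in D}|x_i-x_j|}$ for $D\subset C$. If $C=D\sqcup D'$, then $\cF_D\otimes\cF_{D'}\subset\cF_C$, and we extend operators on this subspace by zero. An operator on $\cF_D$ is identified with its tensor product with the identity of $\cF_{D'}$.

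A bounded operator is \emph{local} if all its iterated commutators with $x$ are bounded. A local operator $A$ on $\cF_C$ is \emph{connected} if $A\rho_C^k$ is bounded for all $k$. Given $C=D\sqcup D'$, we write $A\equiv A'$ for local operators if
\[
(A-A')\Bigl\langle\min_{i\in D,\,j\in D'}|x_i-x_j|\Bigr\rangle^k\quad\text{is bounded for all }k.
\]
A family $(A_C)$ of local operators is \emph{multiplicative} if $A_C\equiv A_D\otimes A_{D'}$ for all splittings, and \emph{additive} if $A_C\equiv A_D+A_{D'}$.\begin{lem}\label{alg}
\begin{enumerate}
\item[\rm(1)] The local operators form a $*$-algebra containing the smooth functions of its self-adjoint elements. If $A$ is local and $w\ge1$ is a Lipschitz function of $x$, then $w^kAw^{-k}$ is bounded for all real $k$. If moreover all $Aw^k$ are bounded, then all $w^kAw^k$ are local.
\item[\rm(2)] $(Z_C)$ is additive if and only if $Z_C=\sum_{D\subset C}z_D$ with connected $z_D$. If $(A_C)$ is multiplicative, then the operators $F_D$ defined recursively by
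\begin{equation}\label{ursell}
A_C=\sum_{\text{partitions }a\text{ of }C}\ \bigotimes_{D\in a}F_D
\end{equation}
are connected.
\item[\rm(3)] Products and adjoints of multiplicative families are multiplicative. Conjugation by a unitary multiplicative family preserves additivity. If $(Z_C)$ is additive, then $(e^{Z_C})$ and $(e^{-M_C+Z_C})$ are multiplicative.
\item[\rm(4)] These statements hold uniformly in parameters. If uniformly connected operators $F$ tend to $0$ in norm, so do the operators $\rho_C^kF\rho_C^k$.
\end{enumerate}
\end{lem}

The proof is in the Appendix.

Suppose that for each composite $s$ we have a local isometry $J_s$ from the channel $\{s\}$ into $\cH_{C_s}$, and that the ranges are mutually orthogonal. These operators are connected, because $\rho_{C_s}=1$ on the channel $\{s\}$. Put $U^{(1)}_C=1$. For $n=2,\dots,N$ and $|D|=n$, put
\begin{equation}\label{dress}
I_D=U_D^{(n-1)}\sum_{C_s=D}J_s,\qquad
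Z^{(n)}_C=\frac\pi2\sum_{D\subset C,\,|D|=n}(I_D^*-I_D),\qquad U_C^{(n)}=e^{Z_C^{(n)}}U_C^{(n-1)}.
\end{equation}
By Lemma~\ref{alg}, $U_C=U_C^{(N)}$ is a unitary multiplicative family. The operator $I_D$ maps $\cF_D\ominus\cF_D'$ isometrically into $\cF_D'$. Hence $e^{Z_D^{(n)}}$ rotates $I_Du$ to $u$ and fixes $\cF'_D\ominus\Ran I_D$. With $J_s=1$ for elementary $s$, we obtain
\begin{equation}\label{UJ}
U_{C_s}^*=J_s\ \text{ on the channel }\{s\},\qquad U_C=U_C^{(|C|-1)}\ \text{ on }\ \cH_C\ominus\bigoplus_{C_s=C}\Ran J_s .
\end{equation}
If the $J_s$ depend on a parameter, are uniformly local and converge in norm, then the $U_C$ are uniformly multiplicative and converge in norm.

Until Section~\ref{sec-lat} we take $J_su=u(\bar x_{C_s})\phi_s(x^{C_s})$. For $\Lambda\ge1$, let $\widehat H_C$ act in the channel $\alpha$ as
\[
H_{\alpha_1}+\sum_{s\in\alpha\setminus\alpha_1}\bigl(p_s^2/|C_s|+\Lambda\bigr),
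\]
where $\alpha_1$ is the set of elementary species in $\alpha$ and $H_\emptyset=0$. Thus $\widehat H_C=H_C$ on $\cH_C$, and $\widehat H_C\ge\Lambda$ on its orthogonal complement.

\begin{lem}\label{form}
The operator $\tH_C=U_C\widehat H_CU_C^*$ has the form
\[
\tH_C=T_C+W^C,\qquad W^C=\sum_{D\subset C}W_D .
\]
Each $W_D$ is self-adjoint and connected, vanishes on $\cF_D\ominus\cF'_D$, and commutes with $\bar x_D$ and with the total momentum of $D$.
\end{lem}

\begin{proof}
We claim that $Y^{(n)}=U^{(n)}\widehat HU^{(n)*}-M$ is additive. This is clear for $n=1$. Assume it for $n-1$, and let $|D|=n$ and $C_s=D$. On the channel $\{s\}$, the eigenvalue equation gives $[M_D,I_D]=(e_s-Y_D^{(n-1)})I_D$, which is connected. So $[Z,M]$ is additive for $Z=Z^{(n)}$, and so is
\[
Y^{(n)}=e^ZY^{(n-1)}e^{-Z}+\int_0^1e^{tZ}[Z,M]e^{-tZ}dt .
\]
Write $Y_C^{(N)}=\sum_Dz_D$ as in Lemma~\ref{alg}(2). By \eqref{UJ}, the channel $\{s\}$ reduces $\tH_{C_s}$, which equals $\omega_s(p_s)$ there. Only $z_{C_s}$ acts in this channel, so it equals $e_s$ there. We let $W_D$ be the part of $z_D$ in $\cF_D'$. Every operator in the construction commutes with the center of mass and the total momentum.
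\end{proof}

\subsection{Stability of the resolvent estimate}

For a pair $\pi=\{s,s'\}$ of species put $b_\pi=\jap{x_s-x_{s'}}^{-d}$. Let $b$ be multiplication by $\sum_{\pi\subset\alpha}b_\pi$ in the channel $\alpha$. It is positive on $\cF_C'$ and zero on the complement. By Lemma~\ref{form}, $W^C=b\Gamma b$ with $\Gamma$ bounded and self-adjoint.

Let $\delta=(\delta_s)$ be real functions in the Fr\'echet space $C_b^\infty(\re^d)$. Replacing $\omega_s$ by $\omega_s+\delta_s$ defines $T_{C,\delta}$ and $\tH_{C,\delta}=T_{C,\delta}+W^C$. We always take $\delta$ near $0$, so both operators are nonnegative. We also write $\cF_C'=L^2(\re^d)\otimes\cG^C$, where the first factor is the center of mass. On this space $T_C=K^2/|C|+T^C$ and $\tH_C=K^2/|C|+\tH^C$.

We need an observation from \cite{IO}. Let $A_1,A_2$ be self-adjoint operators in two different tensor factors, and let $\beta_j$ be $A_j$-smooth in the sense of Kato. Then, by the Schwarz inequality,
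\begin{equation}\label{IO}
\beta_1(A_1+A_2-z)^{-1}\beta_2^*=i\int_0^\infty e^{itz}(\beta_2e^{itA_2})^*\beta_1e^{-itA_1}dt
\end{equation}
is bounded uniformly in $\Im z>0$.

\begin{lem}\label{free}
The following hold uniformly for $\delta$ near $0$.
\begin{enumerate}
\item[\rm(1)] Let $\pi\cap\pi'\ne\emptyset$, and let $T$ be the sum of $\omega_s+\delta_s$ over a subset of a channel containing $\pi$. Then $\|b_\pi e^{-itT}b_{\pi'}\|\lesssim\jap t^{-d/2}$ in that channel.
\item[\rm(2)] $\|b(T_{C,\delta}-z)^{-1}b\|\lesssim1$ for $\Im z\neq0$.
\end{enumerate}
Moreover, $G_0(z)=b(T^C-z)^{-1}b$ and $G_0(z)^*$ extend to bounded, strongly continuous functions on $\Im z\ge0$.
\end{lem}

\begin{proof}
Let $\omega$ be uniformly convex, with bounded derivatives of all orders $\ge2$. Then
\begin{equation}\label{disp}
\|e^{-it\omega(p)}\|_{L^1(\re^d)\to L^\infty(\re^d)}\lesssim|t|^{-d/2},\qquad|t|\ge1 .
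\end{equation}
Indeed, let $r$ be the distance to the critical point of the phase. The region $r\le|t|^{-1/2}$ contributes $O(|t|^{-d/2})$. Outside it, $k=d+1$ integrations by parts bound the integrand by a multiple of $|t|^{-k}(r^{-2k}+r^{-k})$.

In (1), the evolution of the species outside $\pi=\{s,s'\}$ commutes with $b_\pi$ and can be dropped. If $\pi'=\pi$, apply \eqref{disp} in the variable $x_s-x_{s'}$ at fixed total momentum of the pair. If $\pi'=\{s,s''\}$ with $s''\ne s'$, the evolution of $s'$ commutes with $b_{\pi'}$ and can also be dropped. Then apply \eqref{disp} in $x_s$ at fixed $x_{s'},x_{s''}$.

Since $d\ge3$, (1) bounds $b_\pi(T_{C,\delta}-z)^{-1}b_{\pi'}$ for intersecting pairs, and shows that $b_\pi$ is Kato smooth. For disjoint pairs use \eqref{IO}. This proves (2). Finally, if $\phi\in\cG^C$ has compact support, then $\|be^{-itT^C}\phi\|$ is integrable by (1). This gives the continuity on the dense set of vectors $b^{-1}\phi$.
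\end{proof}

We call $\lambda\in\re$ \emph{singular} for $\tH^C$ if $y+G_0(\lambda)\Gamma y=0$ for some nonzero $y\in\cG^C$. In that case the resolvent identity gives
\[
y=\bigl(1-b(\tH^C-z)^{-1}b\Gamma\bigr)\bigl(G_0(z)-G_0(\lambda)\bigr)\Gamma y .
\]
Therefore
\begin{equation}\label{blow}
\|b(\tH^C-z)^{-1}b\|\to\infty\quad\text{as }z\to\lambda,\ \ \Im z\ge0,\ \ z\notin\sigma(\tH^C)\cup\sigma(T^C).
\end{equation}

We say that $C$ is \emph{stable} if for each $E<\Lambda$
\begin{equation}\label{S}
\|b(\tH_{C,\delta}-z)^{-1}b\|\lesssim1\quad\text{for }\Re z\le E,\ \Im z\ne0\text{ and all }\delta\text{ near }0 .
\end{equation}
Single particles are stable, since $b=0$. By \eqref{blow}, a stable cluster has no singular point below $\Lambda$.

\begin{prop}\label{stab}
Suppose that all proper subclusters of $C$ are stable.
\begin{enumerate}
\item[\rm(i)] If $\tH^C$ has no singular point below $\Lambda$, then $C$ is stable.
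\item[\rm(ii)] If $\lambda<\Lambda$ is not singular, then $b(\tH^C-z)^{-1}b$ is bounded for non-real $z$ near $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
If the assertion fails, there are $E<\Lambda$, $\delta^{(n)}\to0$, and $z_n$ with $\Re z_n\le E$ and $\Im z_n>0$, such that
\begin{equation}\label{quasi}
(\tH_{C,n}-z_n)u_n=bf_n,\qquad\|bu_n\|=1,\qquad\|f_n\|\to0 .
\end{equation}
Here the index $n$ on an operator stands for $\delta^{(n)}$. In case (ii) we have $\delta^{(n)}=0$ and $z_n\to\lambda$, and we take $u_n$ supported in $|K|\le1/n$. Since $\Im z_n\|u_n\|^2\le\|f_n\|$ and $\|u_n\|\gtrsim1$, we have $\Im z_n\to0$.

\emph{Step 1: a maximal cluster.} Let $Q_D$ be the projection onto $\cF'_D\otimes\cF_{C\setminus D}$, with $\cF_\emptyset=\mathbb C$. Note that $\rho_D^{-d}Q_D\le b$. By \eqref{quasi} and Lemma~\ref{free}(2),
\[
1\lesssim\|f_n\|+\sum_{D\subset C}\|\rho_D^{-d-1}Q_Du_n\| .
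\]
Choose $D$ maximal among the clusters for which $\rho_D^{-d-1}Q_Du_n$ does not tend to $0$. Put
\[
v_n=Q_Du_n\in\cG^D\otimes\mathcal K,\qquad\mathcal K=L^2(\re^d)\otimes\cF_{C\setminus D}.
\]
For $\phi\in\cG^D$ let $\langle\phi|:\cG^D\otimes\mathcal K\to\mathcal K$ be the partial inner product.

Let $\kappa\in C_0^\infty$ equal $1$ near $0$, and let $p^D$ be the internal momentum of $D$. Since $(T_{C,n}-z_n)u_n$ is bounded, $\|(1-\kappa(p^D/L))v_n\|\lesssim L^{-2}$ for large $L$. Also $\|\rho_D^{-d}v_n\|\le1$, and $\rho_D^{-d-1}\kappa(p^D/L)\rho_D^d$ is compact on $\cG^D$. Approximating it by finite rank operators, we find a compactly supported $\phi_0$ such that, along a subsequence,
\begin{equation}\label{nonzero}
\bigl\|\langle\phi_0|v_n\bigr\|^2\ge c>0 .
\end{equation}

\emph{Step 2: the cluster decouples.} Call $D'$ \emph{crossing} if it meets both $D$ and $C\setminus D$. For all other $D'$, $W_{D'}$ commutes with $Q_D$. Hence
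\begin{equation}\label{veq}
(T_{D,n}+\tH_{C\setminus D,n}-z_n)v_n=-W^Dv_n-r_n+Q_Dbf_n,\qquad r_n=\sum_{D'\text{ crossing}}Q_DW_{D'}u_n .
\end{equation}
For crossing $D'$ we have $Q_DW_{D'}=Q_DW_{D'}Q_{D\cup D'}$ and $\rho_{D\cup D'}\le2\rho_D\rho_{D'}$. By Lemma~\ref{alg}(1), $\rho_D^{-d-1}Q_DW_{D'}\rho_{D\cup D'}^{d+1}$ is bounded. The maximality of $D$ now gives $\rho_D^{-d-1}r_n\to0$. As $r_n$ is bounded,
\begin{equation}\label{rzero}
\langle\psi|r_n\to0\quad\text{for every }\psi\in\cG^D .
\end{equation}

Let $\phi\in\cG^D$ have compact support. Then $\langle\phi|$ contains the factor $b_\pi$ for \emph{every} pair $\pi$ inside $D$. If the pair $\pi'$ has at least one member inside $D$, we can choose $\pi$ to intersect it, and Lemma~\ref{free}(1) gives
\begin{equation}\label{key}
\bigl\|\langle\phi|e^{-itT_{D,n}}b_{\pi'}\bigr\|\lesssim\jap t^{-d/2}.
\end{equation}
In each channel, $W^Dv_n+r_n$ is a sum of such weights $b_{\pi'}$ applied to bounded vectors.

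Let $R_n$ be the inverse of the operator on the left of \eqref{veq}, so that
\[
\langle\phi|R_n=i\int_0^\infty e^{it(z_n-\tH_{C\setminus D,n})}\langle\phi|e^{-itT_{D,n}}dt .
\]
We claim that $\langle\phi|R_nQ_Db$ is uniformly bounded. For the pairs in \eqref{key} this is clear. For the pairs inside $C\setminus D$, fix $E'\in(E,\Lambda)$. Where $\tH_{C\setminus D,n}>E'$, the operator $R_n$ is bounded. Where $\tH_{C\setminus D,n}\le E'$, we use \eqref{IO}: the stability of $C\setminus D$ makes $b\,1_{\le E'}(\tH_{C\setminus D,n})$ uniformly Kato smooth. This proves the claim.

Thus $f_n$ contributes $o(1)$ to $\langle\phi|v_n$. In the other terms \eqref{key} allows dominated convergence in $t$. We may replace $T_{D,n}$ by $T_D$ and $z_n$ by $\Re z_n$, and then drop $r_n$ by \eqref{rzero}. The result is
\begin{equation}\label{LS}
\langle\phi|v_n+i\int_0^\infty e^{itL_n}\langle e^{itT^D}\phi|W^Dv_n\,dt\to0\quad\text{in }\mathcal K,
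\end{equation}
where $L_n=\Re z_n-K^2/|D|-\tH_{C\setminus D,n}\le E$ is self-adjoint in $\mathcal K$, and $K$ is the momentum of $D$.

\emph{Step 3: a singular point.} Represent $\mathcal K$ as $L^2(d\mu_n(\xi))$, so that $L_n$ is multiplication by $\lambda_n(\xi)$. Put $y_n(\xi)=bv_n(\xi)\in\cG^D$, where $b$, $G_0$ and $\Gamma$ now refer to $D$. Then $\int\|y_n\|^2d\mu_n\le1$. Take compactly supported $\phi_1,\phi_2,\dots$ with $b^{-1}\phi_j$ dense, and set
\[
\ell_{j,n}(\xi)=\bigl\langle b^{-1}\phi_j,\bigl(1+G_0(\lambda_n(\xi))\Gamma\bigr)y_n(\xi)\bigr\rangle .
\]
By \eqref{LS}, $\int|\ell_{j,n}|^2d\mu_n\to0$ for each $j$. Choose $m_n\to\infty$ so slowly that $m_n\sum_{j\le m_n}\int|\ell_{j,n}|^2d\mu_n\le1$. Comparing integrals with \eqref{nonzero}, we find a point $\xi_n$ at which
\[
\|y_n\|^2+m_n\sum_{j\le m_n}|\ell_{j,n}|^2<\frac3c\,|\jap{b^{-1}\phi_0,y_n}|^2 .
\]
Divide $y_n(\xi_n)$ by the inner product on the right. Along a subsequence these vectors converge weakly to some $y$ with $\jap{b^{-1}\phi_0,y}=1$, and $\lambda_n(\xi_n)\to\lambda'\in[-\infty,E]$. The adjoint $G_0(\cdot)^*$ is strongly continuous and vanishes at $-\infty$. Hence $\lambda'$ is finite and $y+G_0(\lambda')\Gamma y=0$.

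So $\lambda'$ is singular for $\tH^D$, which forces $D=C$. In case (i) this is a contradiction. In case (ii) it is one as well, because then $\lambda'=\lambda$.
\end{proof}

\subsection{Regular interactions}\label{sec-reg}

We use the following facts about the continuum operators $H^C$.
\begin{itemize}
\item The essential spectrum is $[\Sigma,\infty)$, where $\Sigma$ is the lowest threshold. Away from the thresholds the Mourre estimate holds, and eigenvalues have finite multiplicity and do not accumulate \cite{PSS}.
\item There are no eigenvalues above $|C|c_0$ \cite{FH}.
\item Let $\mathcal B_0^*$ be the space of functions with $R^{-1}\int_{|x^C|\le R}|\psi|^2\to0$ as $R\to\infty$. If $\lambda$ is not a threshold, every solution of $(H^C-\lambda)\psi=0$ in $\mathcal B_0^*$ decays exponentially \cite{AIIS}.
\end{itemize}

We define regular clusters recursively. Single particles are regular. Suppose that all proper subclusters of $C$ are regular. Take all their eigenvalues as species, but no species with cluster $C$. Write $U^\flat$ and $H^\flat$ for the resulting operators $U_C$ and $\tH^C$, with the center of mass removed. The thresholds of $H^C$ are the finitely many numbers $\sum_{s\in\alpha}e_s$. Call $\lambda\in\re$ \emph{good} if
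\[
G(z)=bU^\flat(H^C-z)^{-1}U^{\flat*}b
\]
is bounded for non-real $z$ near $\lambda$. Here the resolvent is extended by zero outside the physical channel.

The cluster $C$ is \emph{regular} if every $\lambda\ge\Sigma$ is good and all eigenvalues of $H^C$ are simple. Good points form an open set containing no eigenvalue. So a regular cluster has finitely many eigenvalues, all isolated, and the recursion can continue. We let $\mathcal R$ be the set of $V$ for which $\{1,\dots,N\}$ is regular. This does not involve $\Lambda$.

The operator $U^\flat$ does not depend on $V_C$. If $Y\in\mathcal S(X^C)$ is small, so is $b^{-1}U^\flat YU^{\flat*}b^{-1}$. By a Neumann series, a compact set of good points therefore stays good under small changes of $V_C$.

\begin{lem}\label{regstab}
If $C$ is regular and all eigenvalues are taken as species, then $C$ is stable for every $\Lambda$.
\end{lem}

\begin{proof}
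By \eqref{UJ}, the physical channel contributes to $b(\tH^C-z)^{-1}b$ the operator $G(z)$ with its poles at the eigenvalues removed. On the other channels $\widehat H_C\ge\Lambda$. By \eqref{blow} there is no singular point below $\Lambda$. Now use Proposition~\ref{stab}(i) and induction on $|C|$.
\end{proof}

Consequently, if the proper subclusters of $C$ are regular and $\Lambda>\lambda$, then $\lambda$ is good if and only if it is not singular for $H^\flat$. The next two lemmas are proved in the Appendix.

\begin{lem}\label{good}
Suppose that the proper subclusters of $C$ are regular.
\begin{enumerate}
\item[\rm(1)] A point that is neither a threshold nor an eigenvalue of $H^C$ is good.
\item[\rm(2)] Let $\lambda\in\re$ and $0<Y\in\mathcal S(X^C)$. Then $\lambda$ is good for $V_C+\theta Y$ for all but countably many small $\theta$.
\end{enumerate}
\end{lem}

\begin{lem}\label{FGR}
If in addition all thresholds are good, there is a real $Y\in C_0^\infty(X^C)$ such that $H^C+\theta Y$ has no eigenvalue in $[\Sigma,\infty)$ for small $\theta\ne0$.
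\end{lem}

\begin{prop}\label{generic}
The set $\mathcal R$ is open and dense, and it contains every $V$ for which $H\ge cH_0$ with some $c>0$ (before the shift by $c_0$).
\end{prop}

\begin{proof}
\emph{Density.} We treat the clusters in order of size, changing only $V_C$ at each step. By Lemma~\ref{good}(2), an arbitrarily small change makes the thresholds good. By Lemmas~\ref{FGR} and \ref{good}(1), a second one makes all of $[\Sigma,\infty)$ good. Further small changes preserve this, and also the finite total multiplicity of the eigenvalues. If $\psi_1\perp\psi_2$ are real eigenfunctions for one eigenvalue, then $\psi_1\psi_2\not\equiv0$ by unique continuation. A perturbation $Y$ with $\jap{\psi_1,Y\psi_2}\ne0$ then splits the eigenvalue at first order. After finitely many such steps $C$ is regular.

\emph{Openness.} Let $V^{(n)}\to V\in\mathcal R$. The isolated simple eigenvalues continue to eigenvalues $e_s^{(n)}\to e_s$, whose eigenfunctions converge and decay exponentially, uniformly in $n$. Use these as the species for $V^{(n)}$. By the proof of Lemma~\ref{form} and by Lemma~\ref{alg}(4), the resulting operator is
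\[
\tH_{C,\delta}+b\,o(1)\,b,\qquad\delta_s=e_s^{(n)}-e_s .
\]
Take $\Lambda>E=Nc_0+1$. By Lemma~\ref{regstab} and a Neumann series, this operator satisfies \eqref{S} for large $n$. Hence, by induction on $|C|$, there are no further eigenvalues and the essential spectrum below $E$ is good. Larger energies are good by Lemma~\ref{good}(1).

\emph{The case $H\ge cH_0$.} Moving the other particles to infinity gives $H^C-|C|c_0\ge-c\triangle$ for every $C$. So there are no eigenvalues, $U^\flat=1$, and the only threshold is $\lambda=|C|c_0$. By Lemma~\ref{free},
\[
0\le b(H^C-\lambda+\varepsilon)^{-1}b\le b(-c\triangle+\varepsilon)^{-1}b\lesssim1 .
\]
By \eqref{blow}, $\lambda$ is not singular. Lemma~\ref{good}(1) and induction finish the proof.
\end{proof}

\subsection{Comparison with the lattice}\label{sec-lat}

From now on $V\in\mathcal R$, and all eigenvalues are species. We may assume $E>0$. Put $\Lambda=E+4$ and $K_0=\sqrt{N\Lambda}$.

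We work with $A_{C,h}=P_h^*e^{-H_{C,h}}P_h$. Besides translation invariance, the bound $H_{C,h}\ge0$ and the form of the one-particle operator, we use only the following property:
\begin{equation}\label{A}
(A_{C,h})\text{ is multiplicative on }(\cH_C)\text{ uniformly in }h\le1,\qquad\|A_{C,h}-e^{-H_C}\|\to0 .
\end{equation}
The convergence follows from \eqref{NT}. For the first part, $e^{-tH_{0,h}}$ is convolution with a measure whose moments are bounded uniformly in $t,h\le1$. So the proof of Lemma~\ref{alg}(3) applies on the lattice, and the kernel of $P_h$ is rapidly decreasing.

\begin{lem}\label{bound}
For small $h$ there are uniformly local isometries $J_{s,h}$ with mutually orthogonal ranges, and real functions $\delta_{s,h}$, such that $\|J_{s,h}-J_s\|\to0$, $\delta_{s,h}\to0$ in $C_b^\infty$, and
\begin{equation}\label{eig}
A_{C_s,h}J_{s,h}u=J_{s,h}e^{-(\omega_s+\delta_{s,h})(p)}u\quad\text{if }\hat u\text{ is supported in }|p|\le K_0 .
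\end{equation}
For elementary $s$, $J_{s,h}=1$.
\end{lem}

\begin{proof}
For elementary $s$, the support condition on $\hat\varphi$ shows that $A_{C_s,h}$ acts on bounded momenta, for small $h$, as the exponential of the lattice symbol; see \cite[Lemma 2.1]{NT}. This symbol converges locally with all derivatives.

Now let $|C|\ge2$. Choose a real $\vartheta\in C_0^\infty(\re^d)$ equal to $K^2/|C|$ on $|K|\le3K_0$, and let $\vartheta_h$ be its $2\pi/h$-periodization. The operators $X_h=e^{\vartheta_h(K)}A_{C,h}$ are self-adjoint and uniformly local. They converge in norm to $X=e^{\vartheta(K)}e^{-H_C}$. Let $\mathcal L_h\subset\cH_C$ be the subspace where $|K|\le3K_0$ modulo $(2\pi/h)\ze^d$. It reduces every operator that commutes with the lattice translations. On it, the spectra of $X$ and $X_h$ lie within $o(1)$ of $\sigma(e^{-H^C})$.

For $C_s=C$, let $g_s$ be a smooth function equal to $1$ near $e^{-e_s}$, with sufficiently small support. Put $q_s=g_s(X)$ and $q_{s,h}=g_s(X_h)$, and add an index $0$ with $q_0=1-\sum q_s$ and $q_{0,h}=1-\sum q_{s,h}$. Define
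\[
S_h=1+\sum_j(q_{j,h}-q_j)q_j,\qquad Z_h=S_h(S_h^*S_h)^{-1/2},\qquad J_{s,h}=Z_hJ_s .
\]
Then $Z_h$ is unitary and uniformly local, and $Z_h\to1$ in norm. On $\mathcal L_h$ both families $q$ are resolutions of the identity into projections, and $S_h=\sum q_{j,h}q_j$. Hence $Z_hq_s=q_{s,h}Z_h$ there.

It follows that $J_{s,h}$ maps the functions with $|p|\le3K_0$ onto $q_{s,h}\mathcal L_h$, which reduces $A_{C,h}$. On these functions $J_{s,h}^*A_{C,h}J_{s,h}$ commutes with the lattice translations, so it is a Fourier multiplier $m_h(p)$. We have $m_h\to e^{-\omega_s}$ uniformly. Uniform locality bounds all derivatives of $m_h$ on $|p|\le2K_0$, so the derivatives converge too. We let $\delta_{s,h}$ be $-\log m_h-\omega_s$, multiplied by a cutoff that equals $1$ on $|p|\le K_0$ and is supported in $|p|<2K_0$.
\end{proof}

Let $U_{C,h}$ be given by \eqref{dress} with the isometries $J_{s,h}$. Let $\widehat A_{C,h}$ be $e^{-\widehat H_C}$ with each factor $e^{-H_{\alpha_1}}$ replaced by $A_{\alpha_1,h}$. Omitting the index $C$, we put
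\[
\widetilde A_h=U_h\widehat A_hU_h^*,\qquad T_h=T_{C,\delta_h},\qquad H_h'=\tH_{C,\delta_h}.
\]
Let $Q$ be the projection onto the states with $|p_s|\ge K_0$ for some $s$, and let $Bu=(bu,Qu)$. Note that $T_h\ge\Lambda$ on $\Ran Q$.

\begin{lem}\label{compare}
As $h\to0$,
\[
\widetilde A_h-e^{-H_h'}=B^*\,o(1)\,B,\qquad\widetilde A_h-e^{-T_h}=B^*\,O(1)\,B .
\]
\end{lem}

\begin{proof}
The three families $\widetilde A_h$, $e^{-H_h'}$ and $e^{-T_h}$ are self-adjoint and uniformly multiplicative. The first two converge in norm to $e^{-\tH_C}$. Expand each of them by \eqref{ursell}, and let $\Delta_D$ be the difference of the operators $F_D$ for two of the families.

In a channel $\{s\}$ of $D$ only the partition with one block contributes. By \eqref{UJ} and \eqref{eig}, all three operators act there as $e^{-\omega_s-\delta_{s,h}}$ on $|p|\le K_0$. So the self-adjoint operator $\Delta_D$ vanishes on these states. On $\cF'_D$ we have $\rho_D^{-d}\le b$. Therefore, for any bounded operator $X$ on $\cF_{C\setminus D}$,
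\[
\Delta_D\otimes X=B^*X'B,\qquad\|X'\|\lesssim\|\rho_D^d\Delta_D\rho_D^d\|\,\|X\| .
\]
The difference of two expansions telescopes into finitely many such terms. Lemma~\ref{alg}(2) and (4) give the claim.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and \ref{hubbard}}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{generic} it remains to prove (i) and (ii). We do so for every cluster $C$.

\emph{Smoothness.} By Lemma~\ref{regstab}, $b(H_h'-z)^{-1}b$ is uniformly bounded for $\Re z\le E+2$ and small $h$. Since
\[
Q(H_h'-z)^{-1}=Q(T_h-z)^{-1}\bigl(1-b\Gamma b(H_h'-z)^{-1}\bigr),
\]
the same holds for $B(H_h'-z)^{-1}B^*$. For $-1\le\Re z\le E+2$ and $0<|\Im z|\le1$, the function $(e^{-\lambda}-e^{-z})^{-1}+e^z(\lambda-z)^{-1}$ is uniformly bounded on $\lambda\ge0$. So $B(e^{-H_h'}-e^{-z})^{-1}B^*$ is uniformly bounded. By Lemma~\ref{compare} and a Neumann series, so is $B(\widetilde A_h-e^{-z})^{-1}B^*$ for small $h$.

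Let $f\in C_0^\infty(\re)$ be real, strictly decreasing on $[0,1]$, and equal to $-\log$ on $[e^{-E-1},1]$. Put $L_h=f(\widetilde A_h)$ and $L_h^0=f(e^{-T_h})$. The resolvent bound gives $\|B1_I(L_h)\|^2\lesssim|I|$ for intervals $I$ below $E+1$. Thus $B$ is $L_h$-smooth there \cite[Theorem XIII.25]{RS}. It is also $L_h^0$-smooth there, by Lemma~\ref{free}.

The multiplier $\exp(i\tau e^{-T_h})$ commutes with $Q$, and its conjugate by $b$ has polynomially growing norm in $\tau$. Apply Duhamel's formula twice to $\exp(i\tau\widetilde A_h)$, once from each side, and integrate against $\hat f$. With Lemma~\ref{compare} this gives
\begin{equation}\label{L}
L_h-L_h^0=B^*\,O(1)\,B .
\end{equation}
For a perturbation that factors through locally smooth operators, the local wave operators exist and are complete \cite[Theorem XIII.31]{RS}. Hence
\[
\cW_h^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itL_h}e^{-itT_h}1_{<E}(T_h)
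\]
maps $\Ran1_{<E}(T_h)$ unitarily onto $\Ran1_{<E}(L_h)$.

\emph{Return to the lattice.} We have $\widehat A_h\le e^{-\Lambda}$ outside $\cH_C$, and $A_{C,h}=0$ on $\ker P_h$. So $\Theta_h=U_hP_h^*$ maps $\Ran1_{<E}(H_{C,h})$ unitarily onto $\Ran1_{<E}(L_h)$, and carries $H_{C,h}$ to $L_h$.

By \eqref{eig}, the vectors $P_hJ_{s,h}1_{<E}(T_h)u$ with $C_s=C$ lie in the range of $\Pi_{C,h}1_{<E}(H_{C,h})$. We claim that they span it. Let $\psi$ in this range be orthogonal to them, and put $\xi_t=\Theta_he^{-itH_{C,h}}\psi$. Then $\xi_t\in\cF_C'+\Ran Q$. The function $\|B\xi_t\|$ is square integrable and uniformly continuous, so it tends to $0$. Since $\psi$ has pure point spectrum in each fiber, $\|1_{\rho_C>R}\,\xi_t\|\to0$ as $R\to\infty$, uniformly in $t$. These facts imply $\xi_t\to0$, so $\psi=0$.

Put $J_{\alpha,h}=\bigotimes_{s\in\alpha}J_{s,h}$. All cluster energies are nonnegative, so
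\[
P_h^*\Pi_{a,h}1_{<E}(H_{a,h})P_h=\sum_{\alpha}J_{\alpha,h}1_{<E}(T_h)J_{\alpha,h}^*,
\]
where $\alpha$ runs over the channels with partition $a$. For $\phi\in\Ran1_{<E}(T_h)$ in such a channel we have $be^{-itT_h}\phi\to0$. By \eqref{eig}, \eqref{UJ} and the multiplicativity of $U_h^*$, as $t\to\pm\infty$,
\begin{align*}
P_h^*e^{-itH_{a,h}}P_hJ_{\alpha,h}\phi&=J_{\alpha,h}e^{-itT_h}\phi=U_h^*e^{-itT_h}\phi+o(1)\\
&=P_h^*e^{-itH_{C,h}}\Theta_h^*\cW_h^\pm\phi+o(1).
\end{align*}
Thus $\Omega^\pm_{a,h}$ exists and
\begin{equation}\label{Omega}
P_h^*\Omega_{a,h}^\pm P_h=U_h^*\cW_h^\pm\sum_\alpha J_{\alpha,h}^* .
\end{equation}
The completeness of $\cW_h^\pm$ now proves (i).

\emph{Convergence.} The above also applies to the continuum system, which we label $h=0$. Let $\hat\phi$ be smooth, with compact support in $\{T_0<E\}$. Then $\|Be^{-itT_h}\phi\|\lesssim\jap t^{-d/2}$ uniformly in small $h$. By \eqref{L}, the limit defining $\cW_h^\pm\phi$ is uniform in $h$. Since $L_h\to L_0$ in norm and $1_{<E}(T_h)\to1_{<E}(T_0)$ strongly, $\cW_h^\pm\to\cW_0^\pm$ strongly. As $E$ is not an eigenvalue of $L_0$,
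\[
\|(\cW_h^\pm)^*\psi\|=\|1_{<E}(L_h)\psi\|\to\|1_{<E}(L_0)\psi\|=\|(\cW_0^\pm)^*\psi\| .
\]
So the adjoints converge strongly as well, and \eqref{Omega} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hubbard}]
Multiplied by $h^{-2}$, the operator becomes $H_{0,h}+\sum h^{-2}v_{ij}((x_i-x_j)/h)$ on $h\ze^{dN}$. We verify \eqref{A}, uniformly in the $v_{ij}$, with the limit $V=0\in\mathcal R$.

By the Feynman--Kac formula, the kernel of the semigroup is dominated by the free one. This gives uniform locality. Deleting some of the $v_{ij}$ changes the weight of a path only on the event $\mathcal E$ that one of the corresponding pairs comes within distance $r_0h$ before time $1$. By the Schwarz inequality, the change in $e^{-H_{C,h}}u(x)$ is at most
\[
\mathbb P_x(\mathcal E)^{1/2}\bigl(e^{-H_{0,h}}|u|^2\bigr)(x)^{1/2}.
\]
If these pairs start at distances at least $r$, then $\mathbb P_x(\mathcal E)\lesssim\jap r^{-k}$ for every $k$. This gives uniform multiplicativity. Transience of the random walk also gives $\mathbb P_x(\mathcal E)\lesssim(h/r)^{d-2}$, while $\|1_{|x_i-x_j|\le r}e^{-H_{0,h}}\|\lesssim r^{d/2}$ for $r\ge h$. Taking $r=\sqrt h$ shows that the semigroup differs from the free one by $o(1)$ in norm.

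The preceding proof therefore applies, with no composite species. It gives completeness below the unshifted energy $1$ for some $h=h(d,N,r_0)$. We take $E_0=h^2$.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{alg}]
Tile $\re^{d|C|}$ by unit cubes. An operator $A$ is local if and only if $\|1_\Delta A1_{\Delta'}\|\lesssim\jap{\operatorname{dist}(\Delta,\Delta')}^{-k}$ for all cubes and all $k$. Necessity follows by dividing a $k$-fold commutator by the $k$th power of a coordinate difference that is large on $\Delta\times\Delta'$. Sufficiency follows from the Schur test. The Schur test also gives the claims on weights in (1); for the second one, first take the geometric mean with the bound by powers of $w^{-1}$. By the Leibniz rule, local operators form a $*$-algebra. For self-adjoint $A$ the $k$-fold commutators of $e^{i\tau A}$ are $O(\jap\tau^k)$, so smooth functions of $A$ are local.

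Fix $C=D\sqcup D'$. By (1), the operators $\equiv0$ form a two-sided $*$-ideal. It contains every local operator that vanishes on $\cF_D\otimes\cF_{D'}$, and every connected operator of a cluster that meets both $D$ and $D'$. A configuration of diameter $R$ has a splitting with separation at least $R/N$. So an operator is connected if and only if it is $\equiv0$ for all splittings.

In \eqref{ursell}, the partitions that refine $\{D,D'\}$ add up to $A_D\otimes A_{D'}$. By induction, all other terms except $F_C$ are $\equiv0$. Hence $F_C\equiv0$. The additive case is the same, and (2) follows.

The first two claims of (3) follow from the ideal property. The operators $e^{-tM_C}$, $0\le t\le1$, are uniformly local. By the Dyson series so are $e^{t(-M_C+Z_C)}$, since a $k$-fold commutator costs only a factor $O(m^k)$ in the term of order $m$. Duhamel's formula then gives
\[
e^{-M_C+Z_C}\equiv e^{-M_C+Z_D+Z_{D'}}\equiv e^{-M_D+Z_D}\otimes e^{-M_{D'}+Z_{D'}},
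\]
and likewise without $M$. All these bounds are uniform. The last claim of (4) follows from $\|\rho^kF\rho^k\|^2\le\|F\|\,\|\rho^{2k}F\rho^{2k}\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{good}]
Suppose that $\lambda$ is not good, and take $\Lambda>\lambda$. There is $y\ne0$ with $y=-G_0(\lambda)g$, where $g=\Gamma y$. The number $\jap{g,G_0(\lambda)g}=-\jap{\Gamma y,y}$ is real, and $\Im G_0(\lambda)\ge0$. Hence
\begin{equation}\label{flux}
G_0(\lambda)^*g=G_0(\lambda)g .
\end{equation}
Put $w=b^{-1}y$ and $w_\varepsilon=-(T^C-\lambda-i\varepsilon)^{-1}bg$. Then $bw_\varepsilon\to y$ and $\varepsilon\|w_\varepsilon\|^2\lesssim1$, so
\[
(H^\flat-\lambda)w_\varepsilon=i\varepsilon w_\varepsilon+b\Gamma(bw_\varepsilon-y)\to0\quad\text{in norm}.
\]
Apply $U^{\flat*}$, which is bounded and invertible on polynomially weighted spaces. The non-physical components tend to $0$, because $\widehat H_C\ge\Lambda$ on them. So $\psi=U^{\flat*}w$ is a nonzero function in the physical channel, and $(H^C-\lambda)\psi=0$.

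(1) For bounded $\zeta$, the kernel of $(-\triangle-\zeta)^{-1}$ in $\re^d$ is $O(|x|^{2-d}+|x|^{-(d-1)/2})$. Use this in the relative coordinate of a pair, at fixed values of the other momenta. Since $d-2\ge(d-1)/2$, we obtain
\[
\|1_{|x^C|\le R}(T^C-\lambda-i0)^{-1}b\|\lesssim R^{1/2},\qquad R\ge1 .
\]
Let $\lambda$ not be a threshold. For compactly supported $g'$, the asymptotics of the free resolvent give
\[
\limsup_{R\to\infty}R^{-1}\|1_{|x^C|\le R}(T^C-\lambda-i0)^{-1}bg'\|^2\lesssim\Im\jap{g',G_0(\lambda)g'} .
\]
By the previous bound this extends to all $g'$. Taking $g'=g$ shows that $w\in\mathcal B_0^*$. Local operators preserve $\mathcal B_0^*$, by interpolation between weighted spaces. So $\psi\in\mathcal B_0^*$, and $\lambda$ is an eigenvalue.

(2) Let $y,y'$ belong to two values $\theta\ne\theta'$ at the same $\lambda$. By \eqref{flux}, $\jap{g,y'}=\jap{y,g'}$. This says that $(\theta-\theta')\int Y\bar\psi\psi'=0$. Since $L^2(Ydx)$ is separable, only countably many $\theta$ can occur.
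\end{proof}

\begin{proof}[Proof of Lemma~\ref{FGR}]
This is the golden rule argument of \cite{AHS}. Since the thresholds are good, the eigenfunctions with eigenvalues in $[\Sigma,\infty)$ span a finite-dimensional space of Schwartz functions. Let $P$ be the projection onto it. Choose $\gamma$ so that $H'=H^C+\gamma P$ has none of these eigenvalues, and fix one of them, $\lambda_0$. A smooth finite rank perturbation does not affect Mourre theory \cite{PSS,AHS}. So $R^\pm(\lambda)=(H'-\lambda\mp i0)^{-1}$ is continuous near $\lambda_0$, as a map from $\jap x^{-1}L^2$ to $\jap xL^2$.

We first construct generalized eigenfunctions. Take a channel $\alpha$ with threshold $\Sigma$. Let $r\omega\in\re^m$, $|\omega|=1$, be the coordinate of the relative motion of its clusters. Let $\chi(\omega)$ be smooth and supported where the cluster centers are distinct. Put
\[
v=\eta(r)r^{-(m-1)/2}e^{ikr}\chi(\omega)\prod_{s\in\alpha}\phi_s,\qquad k=\sqrt{\lambda-\Sigma},
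\]
where $\eta$ cuts off $r\le1$ and $\phi_s=1$ for elementary $s$. Then $g=(H'-\lambda)v\in\jap x^{-1}L^2$, and Green's formula gives $\Im\jap{v,g}=-k\|\chi\|^2$. On the other hand $\Im\jap{R^-(\lambda)g,g}\ge0$. Hence $e_{\chi,\lambda}=v-R^-(\lambda)g$ is nonzero for $\chi\ne0$. It solves $(H'-\lambda)e=0$. Pairing with the eigenfunctions gives $Pe=0$, so $(H^C-\lambda)e=0$. It is continuous in $\lambda$ with values in $\jap xL^2$.

Let $\psi_1,\dots,\psi_q$ be a basis of the eigenspace of $\lambda_0$, and let $\chi_1,\dots,\chi_q$ be linearly independent. The points $(x_1,\dots,x_q)$ with $\det\psi_l(x_j)\ne0$ form a nonempty open set. By unique continuation, the functions $e_{\chi_i,\lambda_0}$ are independent on every open set. So we can also arrange $\det e_{\chi_i,\lambda_0}(x_j)\ne0$. Taking $Y$ close to the sum of the point masses at the $x_j$, we see that
\[
Y\mapsto\det\jap{e_{\chi_i,\lambda_0},Y\psi_l}
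\]
is a nonzero polynomial. Choose a real $Y\in C_0^\infty$ at which these polynomials are nonzero for all the finitely many $\lambda_0$.

Suppose that $H^C+\theta Y$ has an eigenfunction $\psi_\theta$ with eigenvalue $\lambda_\theta\ge\Sigma$ for a sequence of nonzero $\theta\to0$. Compact sets of good points stay good. So by Lemma~\ref{good}(1), a subsequence of $\lambda_\theta$ converges to one of the $\lambda_0$. Normalize $\psi_\theta$ in $\jap xL^2$. From
\[
\psi_\theta=R^+(\lambda_\theta)(\gamma P-\theta Y)\psi_\theta
\]
a further subsequence converges in that space to a nonzero $\psi\in\Ran P$ with $H^C\psi=\lambda_0\psi$. Each $\psi_\theta$ decays exponentially. Pairing its equation with $e_{\chi_i,\lambda_\theta}$ therefore gives $\jap{e_{\chi_i,\lambda_\theta},Y\psi_\theta}=0$. In the limit $\jap{e_{\chi_i,\lambda_0},Y\psi}=0$ for all $i$, which contradicts the choice of $Y$.
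\end{proof}

\end{document}
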